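\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\e}{\epsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\bR}{\underline{\mathrm R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}

\title{Unconditional Time Lower Bounds for Covariance Estimation,\\ Outlier Detection, and Robust Mean Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove lower bounds on the time needed for three problems in high-dimensional statistics. They hold for all randomized real-arithmetic algorithms whose cost does not depend on the covariance, and use no hardness assumption.
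For \emph{covariance estimation}, learning a $d$-dimensional Gaussian in total variation takes exactly $d^{\omega(1,1,2)\pm o(1)}$ operations, where $\omega(\cdot,\cdot,\cdot)$ is the exponent of rectangular matrix multiplication.
By the recently announced values of these exponents this is $d^{25/8\pm o(1)}$, on an input of size $d^3$. So nearly-linear time is impossible in this model, even without outliers.
For \emph{outlier detection} on $d^k$ points, $k>1$, the cost of matching the Mahalanobis score is $d^{\omega(1,1,k)\pm o(1)}$.
For \emph{robust mean estimation} with unknown covariance, an algorithm using rational operations needs $\Omega(d^\omega)$ of them to do better than ignoring the outliers, although the problem without outliers takes $O(d^2)$.
Our main tool is a simulation theorem: on certain Gaussian inputs, an algorithm faster than matrix multiplication learns no more than it could from a small number of linear measurements.
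\end{abstract}

\section{Introduction}

This paper asks: \emph{which problems in robust statistics cannot be solved in nearly-linear time?}
Dong, Hopkins and Li \cite{DHL} showed that a mean can be estimated robustly from $n$ points in $\R^d$ in time $\tO(nd)$, given a bound on the covariance. They left the extension to covariance estimation open. Their outlier detector works best on whitened data, and they note that exact whitening is expensive. We show that there is a real barrier in both places. Below, $\omega(x,y,z)$ is the exponent of multiplying a $d^x\times d^y$ matrix by a $d^y\times d^z$ matrix, and $\omega=\omega(1,1,1)$.

\textbf{Covariance estimation.} Learning $\cN(0,\Sigma)$ in total variation takes $n=\Theta(d^2)$ samples, so nearly-linear time means $\tO(d^3)$. Cheng, Diakonikolas, Ge and Woodruff \cite{CDGW} and Li and Ye \cite{LY} gave robust estimators whose running time is, up to lower-order factors, that of multiplying a $d\times n$ matrix by an $n\times d$ matrix. No superlinear lower bound was known.
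\emph{We show that every estimator needs $d^{\omega(1,1,2)-o(1)}$ operations, however many samples it is given.}
We also determine the exponent at other polynomial accuracies, in both the relative Frobenius and relative operator norms.

\textbf{Outlier detection.} The outliers that bias a covariance estimate can be subtle: their squared Mahalanobis norm may be $d+O(\sqrt d)$ instead of $d$. We show that finding them costs as much as whitening the whole data set, even when $\Sigma$ is known.

\textbf{Robust mean estimation.} The empirical mean of $O(d)$ clean samples has constant Mahalanobis error and takes linear time. If an $\e$-fraction of the samples are outliers, one can average $1/(10\e)$ samples and hope that all are clean. This gives error $O(\sqrt{\e d})$.
\emph{We show that no algorithm using $o(d^\omega)$ rational operations improves on this by more than a constant factor.}
Given $\omega=9/4$ \cite{OAIlower}, this is, to our knowledge, the first unconditional polynomial gap between the time for an estimation problem with outliers and without them.

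\subsection{What do the bounds cover, and why are they not immediate?}

We use the algebraic computation tree model \cite{BenOr}. It allows arithmetic on real numbers, square roots, comparisons, arbitrary constants and randomness. Knowing that matrix multiplication is hard in this model does not by itself say anything about estimation, for two reasons.

\emph{An estimator need not compute any particular function.} It may ignore the empirical covariance, use extra samples, err with constant probability, and make errors as large as the sampling noise. Lower bounds on tensor rank concern exact identities.

\emph{An estimator may branch.} For instance, it can replace one factor of a product by its pattern of signs. On each branch the product is then a linear function, about which tensor rank is silent.

Our results have one important limit. The algorithm must work for every $\Sigma\succ0$ at a cost that does not depend on $\Sigma$, as the empirical covariance does. Our hard instances are extremely ill-conditioned. \emph{We do not rule out} nearly-linear time for well-conditioned $\Sigma$, running times that grow with the condition number, or algorithms that use rounding or bit operations.

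\subsection{Masking: from time to information}

Write $d=2m$ and split the data matrix as
\[
X=(G,\;GB+\delta Z),\qquad G,Z\in\R^{n\times m},\quad B\in\R^{m\times m},\quad \delta\to0 .
\]
All the statistical information is in $Z$, which is \emph{masked} by the product $GB$. To learn anything about $Z$, an algorithm must cancel part of this product exactly. The proof makes this quantitative in three steps.

First, each number the algorithm computes has a leading coefficient as $\delta\to0$, and the limiting output depends only on these coefficients. We collect them into a single function $g$.

Second, if the Hessian of $g$ has rank $K$, then the algorithm contains a way to compute $K/2$ independent linear functions of a matrix product. So a fast algorithm has small $K$.

Third, a function with Hessian rank $K$ has constant gradient along affine subspaces of codimension at most $K$. This alone is not enough, since the position of the subspace depends on the data and might itself carry information. The key point is that for functions produced by a computation, sliding along these subspaces preserves volume. It follows that the algorithm is no more informative than $K$ linear measurements of $Z$. Fano's inequality finishes the proof.

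\subsection{Related work}

\textbf{Robust estimation.} Efficient estimators with dimension-independent error go back to \cite{DKKLMS,LRV}. The estimator of \cite{LY} has a factor $\log\kappa$ in its running time, where $\kappa$ is the condition number. That factor disappears if a constant-factor spectral approximation of $\Sigma$ is supplied, since one can whiten first. Our lower bound holds with this hint, so in that setting the exponent of \cite{LY} is optimal. Earlier computational lower bounds in the area apply to restricted algorithms, such as statistical queries \cite{DKS}, or rest on conjectures \cite{HL}.

\textbf{Matrix multiplication.} Many \emph{exact} problems of linear algebra are as hard as matrix multiplication \cite{BKL,BCS}. Musco et al.\ \cite{MNSUW} reduce triangle detection to high-accuracy spectral problems. The closest result to ours is due to Andrews \cite{Andrews}: every nonzero polynomial vanishing on low-rank matrices is as hard as square matrix multiplication. We use it for mean estimation. It cannot give a bound above $d^\omega$, which is less than the input size in our other two problems when $n\ge d^2$. The equality $\omega=9/4$ was announced this year \cite{OAIupper,OAIlower}, as were upper bounds \cite{Uznanski} and matching lower bounds \cite{Rect} for rectangular exponents.

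\textbf{Techniques.} The vector fields in Section~\ref{sec:info} come from the work of Gordan and Noether on polynomials with vanishing Hessian \cite{GN,Lossen}. Extracting a tensor from the Taylor expansion of a circuit goes back to Strassen (see \cite{BCS}), and degenerating by a Borel subgroup is a standard device. Information bounds for linear measurements appear in, for example, \cite{AKS,SER}. What is new here is the simulation theorem connecting these ideas, and its consequences.

\section{Lower bounds: results and preliminaries}

We write $\|\cdot\|_2$ for the Euclidean and operator norms and $\|\cdot\|_F$ for the Frobenius norm. Samples are the rows of the data matrix. We take $d=2m$ even. For odd $d$, append an independent $\cN(0,1)$ coordinate.

\begin{definition}
A \emph{computation tree} is a finite rooted tree with three kinds of nodes. A computation node produces an input entry, a real constant, or $u\pm v$, $uv$, $u/v$ or $\sqrt u$ for values $u,v$ produced at its ancestors. A branch node has three children and follows the sign of such a value. A leaf outputs a list of such values. An \emph{algorithm} of \emph{cost} $s$ is a probability distribution over trees of depth at most $s$.
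\end{definition}

We assume that trees never divide by zero or take the root of a negative number. Inserting sign tests ensures this and at most doubles the cost.

\subsection{Our results}

\begin{theorem}[Covariance estimation]\label{thm:cov}
Fix $k>1$ and $\Lambda>0$. Suppose that for every $\Sigma\succ0$ an algorithm, given i.i.d.\ samples from $\cN(0,\Sigma)$, outputs $\widehat\Sigma$ with
\[
\|\Sigma^{-1/2}\widehat\Sigma\Sigma^{-1/2}-I\|_F\le\Lambda d^{1-k/2}
\]
with probability at least $2/3$. Then its cost is at least $d^{\omega(1,1,k)-o(1)}$. This holds for any number of samples, and even if the algorithm is given $\Sigma_0$ with $\frac12\Sigma_0\preceq\Sigma\preceq2\Sigma_0$. Conversely, $O(d^k)$ samples and cost $d^{\omega(1,1,k)+o(1)}$ suffice.
\end{theorem}

The case $k=2$ covers learning a Gaussian to a small constant total variation distance, which forces bounded relative Frobenius error \cite{DMR}. Relative operator norm error $d^{-\gamma}$ implies relative Frobenius error $d^{1/2-\gamma}$, so it needs exponent $\omega(1,1,1+2\gamma)$. The empirical covariance attains this as well. A robust estimator must in particular work on clean data, so all these lower bounds apply to it.

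\begin{theorem}[Outlier detection]\label{thm:out}
Fix $k>1$ and let $n=\lceil d^k\rceil$. Each of $n$ independent points is an inlier from $\cN(0,\Sigma)$ with probability $9/10$, and otherwise an outlier from $\cN(0,\Sigma')$, where
\[
0\prec\Sigma\preceq\Sigma'\preceq2\Sigma,\qquad \tr(\Sigma^{-1}\Sigma')\ge d+100\sqrt d .
\]
Suppose that for all such $\Sigma,\Sigma'$ an algorithm, given $\Sigma$ and the points, mislabels at most $n/20$ points in expectation. Then its cost is at least $d^{\omega(1,1,k)-o(1)}$. Conversely, thresholding $x^\top\Sigma^{-1}x$ achieves this guarantee at cost $d^{\omega(1,1,k)+o(1)}$.
\end{theorem}

These outliers shift the covariance by at least $10$ in relative Frobenius norm, so a filter for covariance estimation cannot ignore them.

\begin{theorem}[Robust mean estimation]\label{thm:mean}
There is a constant $C$ such that the following holds for $C\log d/d\le\e\le1/10$. Suppose that for all $\mu$, $\Sigma\succ0$ and distributions $Q$, an algorithm without square roots, given i.i.d.\ samples from $(1-\e)\cN(\mu,\Sigma)+\e Q$, outputs $\widehat\mu$ with
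\[
\|\Sigma^{-1/2}(\widehat\mu-\mu)\|_2\le\sqrt{\e d}/10
\]
with probability at least $2/3$. Then its cost is $\Omega(d^\omega)$.
\end{theorem}

Here $O(d)$ samples suffice statistically for constant error \cite{CGR}, so the natural input size is $d^2$.

\subsection{Matrix multiplication exponents}

Let $\langle a,b,c\rangle$ be the tensor of multiplying an $a\times b$ matrix by a $b\times c$ matrix. Let $\bR$ denote border rank over $\C$.

\begin{fact}[see \cite{LR} and {\cite[Ch.~15]{BCS}}]\label{fact:omega}
The function $\omega(x,y,z)$ is symmetric, homogeneous of degree one, convex, continuous and nondecreasing. Products of the corresponding shape can be computed in $d^{\omega(x,y,z)+o(1)}$ real operations. For $m\ge2$ and positive integers $a,b,c$,
\[
\bR(\langle a,b,c\rangle)\ge m^{\omega(\log_ma,\,\log_mb,\,\log_mc)} .
\]
\end{fact}

Averaging over cyclic shifts gives
\begin{equation}\label{eq:avg}
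\omega(1,1,k)\ge\tfrac{k+2}{3}\,\omega,\qquad\text{so}\qquad \omega(1,1,k)>\omega\quad\text{for }k>1 .
\end{equation}

\paragraph{Numerical values.} The three theorems do not depend on the values of the exponents. To turn them into explicit superlinear bounds, we quote recent preprints that we have not verified.
\begin{itemize}
\item By $\omega=9/4$ \cite{OAIupper,OAIlower}, Theorem~\ref{thm:mean} gives $\Omega(d^{9/4})$. By \eqref{eq:avg}, for $1<k<2$ the bounds in Theorems~\ref{thm:cov} and~\ref{thm:out} exceed the input size $d^{k+1}$ by a factor of at least $d^{(2-k)/4-o(1)}$.
\item The bound $\omega(1,1,2)\le25/8$ is in \cite{Uznanski}, and tightness of the rectangular bounds is announced in \cite{Rect}. This gives the exponent $25/8$ for learning a Gaussian.
\end{itemize}
For a superlinear bound at $k=2$, much less is needed. If $\omega(1,1,2)=3$, then symmetry and convexity give $\omega(1,\frac23,1)=2$. This contradicts the announced value $1/2$ of the dual exponent (see the introduction of \cite{kwise}).

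\section{A simulation theorem for fast algorithms}

A \emph{masked input} is a tuple $(\delta,G,B,GB+\delta Z)$ with $\delta>0$, $G,Z\in\R^{n\times m}$ and $B\in\R^{m\times m}$. Note that the algorithm is told $\delta$ and $B$.

\begin{theorem}[Simulation]\label{thm:sim}
Let $\beta\ge1$, $m\ge2$ and $K=2(1+\ln m)m^{\beta+1}$. Let $\cT$ be a computation tree on masked inputs, of depth $s$ with $18s<m^{\omega(1,1,\beta)}$. Then the following holds for almost every $(G,B)$. The limit
\[
T(Z)=\lim_{\delta\downarrow0}\cT(\delta,G,B,GB+\delta Z)
\]
exists, entrywise in $[-\infty,\infty]$, for almost every $Z$. Moreover, if $Z_0\sim\cN(0,\Gamma_0)$ and $Z_1\sim\cN(0,\Gamma_1)$ are nondegenerate Gaussians on $\R^{n\times m}$ with $\|\Gamma_0^{-1/2}\Gamma_1\Gamma_0^{-1/2}-I\|_2\le\eta\le1/2$, then
\[
\KL\big(T(Z_0)\,\|\,T(Z_1)\big)\le2K\eta^2 .
\]
\end{theorem}

Without the bound on $s$, one could only say this with $nm$ in place of $K$. Our $K$ does not depend on $n$.

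\subsection{Leading coefficients}

Write $\theta=(G,B,Z)$. We first describe what a tree computes as $\delta\to0$.

\begin{lemma}\label{lem:cells}
There are countably many disjoint connected open sets, called \emph{cells}, that cover almost every $\theta$ and have the following properties. On a cell $\Omega$, for all small enough $\delta$ (locally uniformly in $\theta$), the tree follows one fixed path. Each value on this path is either identically zero or has the form
\[
\delta^{e_l}\,h_l(\delta^{1/q},\theta),\qquad l=1,\dots,L\le s,
\]
where $q$ is a positive integer and $qe_l\in\mathbb Z$. With $F_l=h_l(0,\cdot)$:
\begin{enumerate}
\item[(a)] $h_l$ is analytic near $\{0\}\times\Omega$, and $F_l$ has no zero in $\Omega$;
\item[(b)] $F_l$ is a polynomial in $\theta$ and $|F_1|^{\pm1/2},\dots,|F_{l-1}|^{\pm1/2}$;
\item[(c)] if a continuous curve $\theta(t)$, $t\in[0,1]$, lies in $\Omega$ for $t<1$, and every $F_l(\theta(t))$ is constant for $t<1$, then $\theta(1)\in\Omega$.
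\end{enumerate}
\end{lemma}

\begin{proof}
We walk down the tree and maintain a connected open set $\Omega_l$, starting from the whole space $\Omega_0$. We also maintain that all Taylor coefficients of $h_l$ in its first variable lie in the ring
\[
\cO_{l-1}=\R[\theta,|F_1|^{\pm1/2},\dots,|F_{l-1}|^{\pm1/2}] .
\]

Suppose $l-1$ nonzero values have been produced. At a branch node, the sign of the tested value is constant on $\Omega_{l-1}$ for small $\delta$, so the next node is determined. At a computation node, the new value is $\delta^eh(\delta^{1/q},\theta)$ with $h$ analytic near $\{0\}\times\Omega_{l-1}$ and with coefficients in $\cO_{l-1}$. This is clear for inputs, constants, sums and products. It holds for reciprocals and square roots (doubling $q$) because the operand's leading coefficient has no zero.

If all coefficients of $h$ vanish on $\Omega_{l-1}$, the value is zero. Otherwise let $F_l$ be the first coefficient that is not identically zero, and factor out the corresponding power of $\delta$. The zero set of $F_l$ is null, since $F_l$ is analytic and $\Omega_{l-1}$ is connected. We continue separately with each connected component $\Omega_l$ of $\Omega_{l-1}\setminus\{F_l=0\}$. The cells are the sets reached at the leaves, and (a) and (b) hold.

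For (c), induct on $l$. If $\theta(1)\in\Omega_{l-1}$, then $F_l(\theta(1))=F_l(\theta(0))\ne0$ by continuity. So the whole curve lies in one component of $\Omega_{l-1}\setminus\{F_l=0\}$, namely $\Omega_l$.
\end{proof}

Fix $(G,B)$ and a cell $\Omega$. Introduce auxiliary variables $c\in\R^s$, write $x=(c,Z)\in\R^D$ with $D=s+nm$, and define
\begin{equation}\label{eq:g}
g(c,Z)=\sum_{l=1}^Lc_l\,F_l(G,B,Z) .
\end{equation}
A \emph{region} is a connected component of $\R^s\times\{Z:(G,B,Z)\in\Omega\}$. Note that $F_l=\partial g/\partial c_l$, so the gradient of $g$ determines every leading coefficient.

\subsection{Proof of Theorem~\ref{thm:sim}}

The following definition describes statistics that behave like $K$ linear measurements.

\begin{definition}
An open set $U\subseteq\R^D$ is \emph{$K$-foliated} if it is equipped with a continuous map $H:U\to\R^{D\times(D-r)}$, for some $r\le K$, such that $H(x)$ has full column rank and, for every $u\in\R^{D-r}$, the map
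\[
\tau_u(x)=x+H(x)u
\]
sends $U$ to $U$, satisfies $H\circ\tau_u=H$, and preserves Lebesgue measure. The orbits of the $\tau_u$ are affine subspaces of codimension $r$, called \emph{leaves}. A measurable function on $\R^D$ is \emph{$K$-linear} if, up to a null set, $\R^D$ is a countable disjoint union of $K$-foliated sets on whose leaves the function is constant.
\end{definition}

We need three lemmas, which are proved in the next two sections.

\begin{lemma}\label{lem:rank}
Under the hypotheses of Theorem~\ref{thm:sim}, the Hessian $\nabla^2g$ has rank at most $K$ at every point of every region.
\end{lemma}

\begin{lemma}\label{lem:leaves}
If $\nabla^2g$ has rank at most $K$ throughout a region, then the region contains a $K$-foliated set of full measure on whose leaves $\nabla g$ is constant.
\end{lemma}

\begin{lemma}\label{lem:kl}
Let $T$ be $K$-linear, and let $x_i\sim\cN(0,\Gamma_i)$ be nondegenerate with $\|\Gamma_0^{-1/2}\Gamma_1\Gamma_0^{-1/2}-I\|_2\le\eta<1$. Then $\KL(T(x_0)\|T(x_1))\le K\eta^2/(1-\eta^2)$.
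\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sim} given the lemmas]
By Fubini's theorem, for almost every $(G,B)$ the regions cover almost all of $\R^D$. On a region, an output $\delta^{e_l}h_l$ tends to $0$, to $F_l$ or to $\operatorname{sign}(F_l)\cdot\infty$, according to whether $e_l$ is positive, zero or negative. So $T$ exists, and on each region it is a function of $\nabla g$. By Lemmas~\ref{lem:rank} and~\ref{lem:leaves}, the map $(c,Z)\mapsto T(Z)$ is $K$-linear. Let $c\sim\cN(0,I_s)$ be independent of $Z$ under both distributions. This does not change $\eta$, and Lemma~\ref{lem:kl} gives the claim.
\end{proof}

\section{Fast algorithms have Hessians of low rank}

In this section we prove Lemma~\ref{lem:rank}. We begin with two facts about tensors.

\begin{lemma}\label{lem:cubic}
Let $f(w,U,V)$ be computed from affine functions by linear operations and $M$ products, reciprocals and square roots, where each reciprocal and root is applied to a value that is nonzero at the origin. Then the part of the Taylor series of $f$ at the origin that is linear in each of $w,U,V$ is a tensor of rank at most $6M$.
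\end{lemma}

\begin{proof}
Write $p^{[j]}$ for the degree-$j$ part of a value $p$. If the $i$th nonlinear operation is a product $pp'$, put $Q_i=p^{[1]}p'^{[1]}$. If it is a reciprocal or root of $p$, put $Q_i=(p^{[1]})^2$. By induction, the quadratic and cubic parts of every value lie in the ideal generated by $Q_1,\dots,Q_M$. Hence $f^{[3]}=\sum_i\ell_iQ_i$ with linear forms $\ell_i$. This is a sum of $M$ products of three linear forms, and the trilinear part of each product has rank at most $6$.
\end{proof}

For a subspace $\cW\subseteq\C^{n\times m}$, let $T_\cW$ be the trilinear form $\tr(W^\top UV)$ on $\cW\times\C^{n\times m}\times\C^{m\times m}$. It computes $\dim\cW$ linear functions of the product $UV$.

\begin{lemma}\label{lem:partial}
If $\beta\ge1$ and $\dim\cW\ge(1+\ln m)m^{\beta+1}$, then $\bR(T_\cW)\ge m^{\omega(1,1,\beta)}$.
\end{lemma}

\begin{proof}
Consider the subspaces $\cW'$ with $\dim\cW'=\dim\cW$ and $\bR(T_{\cW'})\le\bR(T_\cW)$. They form a nonempty closed subvariety of the Grassmannian, invariant under $\mathrm{GL}_n\times\mathrm{GL}_m$. By Borel's fixed point theorem, one of them is invariant under the triangular subgroup. Such a subspace is spanned by the matrix units in a Young diagram, with column lengths $a_1\ge\dots\ge a_m\ge0$. Since
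\[
\dim\cW=\sum_ba_b\le(1+\ln m)\max_b b\,a_b,
\]
the diagram contains an $a\times b$ rectangle with $b\le m$ and $ab\ge m^{\beta+1}$. Restricting to this rectangle gives $\bR(T_\cW)\ge\bR(\langle a,m,b\rangle)$.

Put $y=\log_ma$ and $z=\log_mb$. Then $z\le1\le y$ and $y+z-1\ge\beta$. The point $(y+z-1,1,1)$ is a convex combination of $(y,1,z)$ and $(z,1,y)$. By Fact~\ref{fact:omega},
\[
\log_m\bR(\langle a,m,b\rangle)\ge\omega(y,1,z)\ge\omega(y+z-1,1,1)\ge\omega(1,1,\beta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
Fix a point $(c,Z)$ of a region, and let $\mathsf H$ be the Hessian of $g$ there. Take new variables $w=(w_c,w_Z)\in\R^D$, $U\in\R^{n\times m}$ and $V\in\R^{m\times m}$. For small $t>0$, run the operations on the path of the cell on the input
\[
\delta=t^2,\qquad G'=G+tU,\qquad B'=B+tV,\qquad Y'=GB+t(UB+GV)+t^2(Z+w_Z),
\]
replacing the identically zero values by the constant $0$. This input is \emph{affine} in $(w,U,V)$. It is also a masked input, because
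\[
Y'=G'B'+\delta\,(Z+w_Z-UV) .
\]
Multiply the $l$th nonzero value by $\delta^{-e_l}(c+w_c)_l$ and add the results. For $(w,U,V)$ near the origin this computes
\[
f_t(w,U,V)=\sum_l(c+w_c)_l\;h_l\big(t^{2/q},\,G+tU,\,B+tV,\,Z+w_Z-UV\big).
\]
It uses at most $3s$ nonlinear operations, counting a division as two. By Lemma~\ref{lem:cubic}, the trilinear part of $f_t$ has rank at most $18s$.

The $h_l$ are analytic, so as $t\to0$ the Taylor coefficients of $f_t$ converge to those of $g(c+w_c,Z+w_Z-UV)$. The trilinear part of that function is $-\mathsf H\big(w,(0,UV)\big)$, which therefore has border rank at most $18s$. This tensor restricts to $T_\cW$, where $\cW$ is the row space of the submatrix of $\mathsf H$ formed by the $Z$-columns. Since $18s<m^{\omega(1,1,\beta)}$, Lemma~\ref{lem:partial} gives $\dim\cW<K/2$.

Finally, $g$ is linear in $c$, so the $(c,c)$ block of $\mathsf H$ is zero. By symmetry of $\mathsf H$, the $c$-columns have rank at most $\dim\cW$. Hence $\operatorname{rank}\mathsf H\le2\dim\cW<K$.
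\end{proof}

\section{Hessians of low rank carry little information}\label{sec:info}

\subsection{Constructing the leaves}

\begin{proof}[Proof of Lemma~\ref{lem:leaves}]
Let $\cO$ be the ring of functions on the region generated by the coordinates of $x$ and the functions $|F_l|^{\pm1/2}$. It is a domain, since these functions are analytic and the region is connected. By Lemma~\ref{lem:cells}(b) and induction on $l$, it is closed under partial derivatives and algebraic over $\R(x)$. In particular, the components of $\Phi=\nabla g$ lie in $\cO$.

\emph{The vector fields.} Reorder the components so that $\Phi_1,\dots,\Phi_r$ is a maximal algebraically independent subset. In characteristic zero, algebraically independent algebraic functions have linearly independent gradients at some point. So $r\le K$.

For each $j>r$, choose a nonzero polynomial $R_j(y_1,\dots,y_r,y_j)$ with $R_j(\Phi)=0$ and of least degree in $y_j$. By minimality, $(\partial R_j/\partial y_j)(\Phi)$ is not identically zero. Let $U$ be the part of the region where none of these $D-r$ functions vanishes. It is open and has full measure. Let $H(x)$ be the matrix with columns $(\nabla R_j)(\Phi(x))$, $j>r$. Its last $D-r$ rows form an invertible diagonal matrix on $U$, so it has full column rank there. Differentiating $R_j(\Phi)=0$ and using the symmetry of the Hessian gives
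\[
\nabla^2g(x)\,H(x)=0 .
\]

\emph{The flow is by translations.} Fix $u$, and follow the vector field $H(x)u$ from a point $x\in U$. By the last display, $\Phi$ is constant along the trajectory. Since $H$ is a function of $\Phi$, the trajectory is the line $x+tH(x)u$. The $F_l$ are components of $\Phi$, so they are constant too, and by Lemma~\ref{lem:cells}(c) the line never leaves the region. It stays in $U$ because $U$ is defined by conditions on $\Phi$. Thus $\tau_u$ maps $U$ to $U$, preserves $\Phi$ and $H$, and has inverse $\tau_{-u}$.

\emph{The flow preserves volume.} The Jacobian determinant $J(u,x)$ of $\tau_u$ at $x$ is a polynomial in $u$ with coefficients in $\cO$. For $f\in\cO$ and fixed $x$, the function $u\mapsto f(\tau_ux)$ is a polynomial, because the coordinates are affine in $u$ and the other generators of $\cO$ are constant on leaves. The chain rule gives
\[
J(-u,\tau_ux)\,J(u,x)=1 .
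\]
For fixed $x$, both factors are polynomials in $u$, so both are constant. Hence $J(u,x)=J(0,x)=1$.
\end{proof}

\subsection{Bounding the divergence}

\begin{proof}[Proof of Lemma~\ref{lem:kl}]
Being $K$-linear is preserved by invertible linear changes of coordinates. So we may assume $\Gamma_0=I$ and $\Gamma_1=I+\Delta$ with $\|\Delta\|_2\le\eta$. Let $p_0,p_+,p_-$ be the densities of $\cN(0,I)$, $\cN(0,I+\Delta)$ and $\cN(0,I-\Delta)$. Write $\E_0$ for expectation under $p_0$.

For $f\ge0$, let $\bar f(x)=\int f(\tau_ux)\,du$ be the integral of $f$ over the leaf through $x$. Since each $\tau_u$ preserves measure, Tonelli's theorem gives $\int\bar f\,h=\int f\,\bar h$ for all $f,h\ge0$. Let $\psi\ge0$ be constant on leaves, and take $f=p_0$ and $h=\psi p/\bar p_0$. This gives
\begin{equation}\label{eq:disint}
\int\psi\,p=\E_0\big[\psi\,\bar p/\bar p_0\big]
\end{equation}
for any $p\ge0$. In particular, on the $\sigma$-algebra of measurable unions of leaves, the likelihood ratio of $p_\pm$ to $p_0$ is $L_\pm=\bar p_\pm/\bar p_0$.

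Write the leaf through $x$ as $\{x':A^\top x'=y\}$, where $A\in\R^{D\times r}$ has orthonormal columns. Put $M=A^\top\Delta A$, so that $\|M\|_2\le\eta$. Integrating a Gaussian density over the leaf gives a marginal density at $y$, times a factor depending only on the leaf. So $L_\pm$ is the ratio of the densities of $\cN(0,I\pm M)$ and $\cN(0,I)$ at $y$. Therefore
\[
-\ln L_+-\ln L_-=y^\top M^2(I-M^2)^{-1}y+\tfrac12\ln\det(I-M^2)\le\frac{\eta^2}{1-\eta^2}\,\|y\|_2^2 .
\]

It remains to bound $\E_0\|y\|_2^2$. On each leaf, the average of $\|x\|_2^2$ with weight $p_0$ is $\|y\|_2^2+D-r$. So \eqref{eq:disint}, with $\psi=1$ and $p=\|x\|_2^2\,p_0$, gives $D=\E_0[\|y\|_2^2+D-r]$. That is, $\E_0\|y\|_2^2=\E_0\,r\le K$.

The numbers $\E_0[-\ln L_\pm]$ are Kullback--Leibler divergences, so both are nonnegative. Their sum is at most $K\eta^2/(1-\eta^2)$. Since $T$ is constant on leaves, data processing bounds $\KL(T(x_0)\|T(x_1))$ by $\E_0[-\ln L_+]$.
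\end{proof}

\section{Covariance estimation and outlier detection: putting it all together}

In both proofs, $G$ and $B$ have independent standard Gaussian entries. If the rows of $Z$ are drawn from $\cN(0,S)$, then given $B$, the rows of $(G,GB+\delta Z)$ are i.i.d.\ centered Gaussians with covariance
\[
\Sigma(S)=\begin{pmatrix}I&B\\B^\top&B^\top B+\delta^2S\end{pmatrix}\succ0 .
\]
The matrix $\Sigma(I)$ can be computed from a masked input in $m^{\omega+o(1)}$ operations.

Fix $\beta\in(1,k)$. We will show that for large $d$, no algorithm as in Theorem~\ref{thm:cov} or~\ref{thm:out} has cost below $m^{\omega(1,1,\beta)}/20$. Letting $\beta\to k$ then gives the lower bounds. So suppose there is such an algorithm. By \eqref{eq:avg}, Theorem~\ref{thm:sim} still applies after we add $m^{\omega+o(1)}$ operations to it, and $K=O(m^{\beta+1}\log m)$.

\subsection{Proof of Theorem~\ref{thm:cov}}

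Let $\e=\Lambda d^{1-k/2}$, and note that $\e/\sqrt m\to0$. For a suitable constant $C$, at least half of the symmetric $m\times m$ sign matrices have operator norm at most $C\sqrt m$. Let $W$ be uniform among those, and put
\[
S=I+\frac{8\e}{m}W .
\]
For large $d$ we have $\|S-I\|_2\le1/2$ and $\|S^{-1}-I\|_2\le\eta:=16C\e/\sqrt m\le1/2$.

Draw the rows of $Z$ from $\cN(0,S)$. Run the algorithm on $(G,GB+\delta Z)$ with the hint $\Sigma_0=\Sigma(I)$. Then use $m^{\omega+o(1)}$ more operations to output
\[
\widehat S=\delta^{-2}P^\top\widehat\Sigma P,\qquad P=\begin{pmatrix}-B\\I\end{pmatrix}.
\]
Since $P^\top\Sigma(S)P=\delta^2S$, the matrix $\delta^{-1}\Sigma(S)^{1/2}PS^{-1/2}$ has orthonormal columns. So whenever the algorithm succeeds, $\|S^{-1/2}\widehat SS^{-1/2}-I\|_F\le\e$, and hence $\|\widehat S-S\|_F\le2\e$.

This has probability at least $2/3$ for every $\delta$. By Fatou's lemma, with probability at least $2/3$ it holds for infinitely many $\delta\in\{1,\frac12,\frac13,\dots\}$. So the limit $T$ of $\widehat S$ satisfies
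\begin{equation}\label{eq:success}
\Pr\big[\|T-S\|_F\le2\e\big]\ge2/3 .
\end{equation}

Let $\xi$ denote the random tree together with $G$ and $B$. It is independent of $W$. Mutual information is at most the average divergence from any fixed reference law, and we use the law of $T$ under $S=I$. By Theorem~\ref{thm:sim},
\[
\mathrm I(W;T\mid\xi)\le2K\eta^2=O\big(m^{\beta+1}\log m\cdot m^{1-k}\big)=o(m^2).
\]

Let $N=m(m+1)/2$. If $\|T-S\|_F\le2\e$, then the signs of $T-I$ disagree with $W$ in at most $m^2/16\le N/4$ of the $N$ upper triangular entries. By Hoeffding's inequality, a fixed matrix $T$ has this property with probability at most $2e^{-N/8}$ over $W$. Fano's inequality now gives
\[
\Pr\big[\|T-S\|_F\le2\e\big]\le\frac{o(m^2)+\ln2}{N/8-\ln2}=o(1),
\]
contradicting \eqref{eq:success}.

For the converse, the second moment matrix of $n$ samples has expected squared relative Frobenius error $(d^2+d)/n$. Take $n=O(d^k)$ and apply Markov's inequality and Fact~\ref{fact:omega}. \qed

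\subsection{Proof of Theorem~\ref{thm:out}}

Let $\eta=200/\sqrt d$, $\Sigma=\Sigma(I)$ and $\Sigma'=\Sigma((1+\eta)I)$. For large $d$ we have $\Sigma\preceq\Sigma'\preceq2\Sigma$, and $\tr(\Sigma^{-1}\Sigma')=d+m\eta=d+100\sqrt d$. Let $b\in\{0,1\}^n$ have i.i.d.\ Bernoulli$(1/10)$ entries, and draw row $i$ of $Z$ from $\cN(0,(1+\eta b_i)I)$. Compute $\Sigma$ from the masked input and run the algorithm.

By bounded convergence, the limiting labels $T\in\{0,1\}^n$ differ from $b$ in at most $n/20$ places in expectation. With $\xi$ as above and $h$ the binary entropy, the rate--distortion bound for a Bernoulli source gives
\[
\mathrm I(b;T\mid\xi)\ge n\big(h(1/10)-h(1/20)\big)=\Omega(m^k).
\]
On the other hand, Theorem~\ref{thm:sim} with the reference law $b=0$ gives
\[
\mathrm I(b;T\mid\xi)\le2K\eta^2=O(m^\beta\log m)=o(m^k),
\]
a contradiction.

For the converse, $x^\top\Sigma^{-1}x$ has mean $d$ for an inlier and mean at least $d+100\sqrt d$ for an outlier. Its variance is at most $8d$ in both cases. By Chebyshev's inequality, the threshold $d+50\sqrt d$ mislabels each point with probability at most $8/2500$. All the scores are obtained from one inversion of a positive definite matrix and one product of an $n\times d$ matrix with a $d\times d$ matrix. \qed

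\section{Robust mean estimation with unknown covariance}

In this section the algorithm is not told $B$. We use the following theorem of Andrews.

\begin{fact}[\cite{Andrews}]\label{fact:andrews}
In characteristic zero, every circuit computing a nonzero polynomial in the ideal generated by the $4r\times4r$ minors of a generic matrix uses at least $\frac16\bR(\langle r,r,r\rangle)$ multiplications.
\end{fact}

The minors of size $m+1$ generate the ideal of matrices of rank at most $m$, and the matrices $(G,GB)$ are Zariski dense in that variety. So a nonzero polynomial that vanishes on every $(G,GB)$ needs $\Omega(d^\omega)$ multiplications.

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Suppose the cost is $s\le c\,d^\omega$ for a small constant $c$, and let $d$ be large. A path reads at most $s$ samples. The samples are i.i.d., so after renaming them in the order in which they are first read, we may assume $n\le s\le d^3$. Put $R=\sqrt{\e d}/10$ and $k=\lceil2/\e\rceil\le3/\e$.

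\emph{The instance.} Let $\nu=d\,e_1\in\R^m$. The rows $g_i$ of $G$ are drawn from $\cN(\nu,I)$, and $B$ and $Z$ have standard Gaussian entries. Mark each row independently with probability $\e$, and let $Z'$ be $Z$ with the unmarked rows set to zero. For $t>0$ the input is $(G,Y_t)$, where
\[
Y_t=GB+tZ'+t^2(Z-Z').
\]
Given $B$, this is a valid input in which the marked rows are the outliers. The inlier mean is $(\nu,B^\top\nu)$. The squared Mahalanobis error of an output $(\widehat u,\widehat v)$ is
\begin{equation}\label{eq:maha}
\|\widehat u-\nu\|_2^2+t^{-4}\|\widehat v-B^\top\widehat u\|_2^2 .
\end{equation}

\emph{The tree is smooth near the input.} Every value in a tree is a quotient of two polynomials, each computable with $O(s)$ multiplications. By Fact~\ref{fact:andrews}, none of the nonzero ones vanishes on all matrices $(G,GB)$. So for almost every $(G,B)$, the tree follows a single path in a neighborhood of $X_0=(G,GB)$, and its output is a rational function regular at $X_0$. Put $\rho(Y)=\widehat v(G,Y)-B^\top\widehat u(G,Y)$. Write the derivative of $\rho$ at $Y=GB$ as
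\[
\mathcal L(\dot Y)=\sum_iL_i\dot y_i,
\]
where $\dot y_i$ is row $i$ of $\dot Y$ and $L_i\in\R^{m\times m}$. The $L_i$ depend only on the tree, $G$ and $B$.

With probability at least $2/3$, the algorithm succeeds for infinitely many $t\in\{1,\frac12,\frac13,\dots\}$. We have $\rho(Y_t)=\rho(GB)+t\mathcal L(Z')+O(t^2)$. So on this event, \eqref{eq:maha} forces
\begin{equation}\label{eq:three}
\rho(GB)=0,\qquad\mathcal L(Z')=0,\qquad\|\widehat u(X_0)-\nu\|_2\le R .
\end{equation}

\emph{The output is a combination of few samples.} Up to a null event, the second condition in \eqref{eq:three} implies $L_i=0$ for every marked row $i$. The marks are independent of the $L_i$. So the probability that \eqref{eq:three} holds and more than $k$ of the $L_i$ are nonzero is at most $(1-\e)^k\le e^{-2}$.

For each path, $\widehat v(G,GB)-B^\top\widehat u(G,GB)$ is a rational function of $(G,B)$. Up to a null event, the first condition in \eqref{eq:three} implies that it vanishes identically. Differentiating in $B$ gives $\mathcal L(G\dot B)=\dot B^\top\widehat u(X_0)$ for every $\dot B$. Take $\dot B=ae_1^\top$ and compare first coordinates. Since $a$ is arbitrary,
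\[
\widehat u(X_0)=\sum_iw_ig_i,\qquad w_i=(L_i)_{11}.
\]
So with probability at least $2/3-e^{-2}>1/2$, some $w$ with at most $k$ nonzero entries satisfies $\|\sum_iw_ig_i-\nu\|_2\le R$.

\emph{No such combination exists.} Write $g_i=\nu+\zeta_i$, and let $\Pi$ be the projection orthogonal to $e_1$. We have $k\log n\le9d/C$. For large $C$, the standard bounds on the singular values of a Gaussian matrix \cite{DS} and a union bound over supports show the following. With probability $1-o(1)$, every $w$ with at most $k$ nonzero entries satisfies
\[
\Big\|\Pi\sum_iw_i\zeta_i\Big\|_2\ge\tfrac12\sqrt m\,\|w\|_2,\qquad\Big\|\sum_iw_i\zeta_i\Big\|_2\le2\sqrt m\,\|w\|_2 .
\]
Suppose such a $w$ has $\|\sum_iw_ig_i-\nu\|_2\le R$. Applying $\Pi$ gives $\|w\|_2\le2R/\sqrt m$. Hence
\[
\Big|\sum_iw_i\Big|\le2R\sqrt{k/m}\le\sqrt6/5<1/2 .
\]
But then $\|\sum_iw_ig_i-\nu\|_2\ge\|\nu\|_2/2-4R=d/2-4R>R$, a contradiction.
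\end{proof}

\begin{thebibliography}{99}
\bibitem{Andrews} R. Andrews. On matrix multiplication and polynomial identity testing. FOCS 2022.
\bibitem{AKS} M. Azizyan, A. Krishnamurthy, A. Singh. Extreme compressive sampling for covariance estimation. \emph{IEEE Trans. Inf. Theory}, 2018.
\bibitem{BenOr} M. Ben-Or. Lower bounds for algebraic computation trees. STOC 1983.
\bibitem{BCS} P. B\"urgisser, M. Clausen, M. A. Shokrollahi. \emph{Algebraic Complexity Theory}. Springer, 1997.
\bibitem{BKL} P. B\"urgisser, M. Karpinski, T. Lickteig. Some computational problems of linear algebra as hard as matrix multiplication. \emph{Computational Complexity}, 1991.
\bibitem{CGR} M. Chen, C. Gao, Z. Ren. Robust covariance and scatter matrix estimation under Huber's contamination model. \emph{Ann. Statist.}, 2018.
\bibitem{CDGW} Y. Cheng, I. Diakonikolas, R. Ge, D. Woodruff. Faster algorithms for high-dimensional robust covariance estimation. COLT 2019.
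\bibitem{DS} K. Davidson, S. Szarek. Local operator theory, random matrices and Banach spaces. \emph{Handbook of the Geometry of Banach Spaces}, 2001.
\bibitem{DMR} L. Devroye, A. Mehrabian, T. Reddad. The total variation distance between high-dimensional Gaussians. arXiv:1810.08693.
\bibitem{DKKLMS} I. Diakonikolas, G. Kamath, D. Kane, J. Li, A. Moitra, A. Stewart. Robust estimators in high dimensions without the computational intractability. FOCS 2016.
\bibitem{DKS} I. Diakonikolas, D. Kane, A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. FOCS 2017.
\bibitem{DHL} Y. Dong, S. B. Hopkins, J. Li. Quantum entropy scoring for fast robust mean estimation and improved outlier detection. arXiv:1906.11366.
\bibitem{GN} P. Gordan, M. Noether. Ueber die algebraischen Formen, deren Hesse'sche Determinante identisch verschwindet. \emph{Math. Ann.}, 1876.
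\bibitem{HL} S. B. Hopkins, J. Li. How hard is robust mean estimation? COLT 2019.
\bibitem{LRV} K. Lai, A. Rao, S. Vempala. Agnostic estimation of mean and covariance. FOCS 2016.
\bibitem{LY} J. Li, G. Ye. Robust Gaussian covariance estimation in nearly-matrix multiplication time. NeurIPS 2020.
\bibitem{Lossen} C. Lossen. When does the Hessian determinant vanish identically? \emph{Bull. Braz. Math. Soc.}, 2004.
\bibitem{LR} G. Lotti, F. Romani. On the asymptotic complexity of rectangular matrix multiplication. \emph{Theoret. Comput. Sci.}, 1983.
\bibitem{MNSUW} C. Musco, P. Netrapalli, A. Sidford, S. Ubaru, D. Woodruff. Spectrum approximation beyond fast matrix multiplication: algorithms and hardness. ITCS 2018.
\bibitem{OAIupper} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, October 2, 2026.
\bibitem{OAIlower} OpenAI. The matrix multiplication exponent is nine fourths. Preprint, November 24, 2026.
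\bibitem{SER} M. Simchowitz, A. El Alaoui, B. Recht. Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. STOC 2018.
\bibitem{Uznanski} P. Uzna\'nski. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494.
\bibitem{Rect} The exponents for rectangular matrix multiplication are also tight. Preprint, 2026, as cited in arXiv:2612.07975.
\bibitem{kwise} Rectangular $k$-wise matrix multiplication, triangle listing, and unified fine-grained refutations. arXiv:2612.27091.
\end{thebibliography}

\end{document}
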